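\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\by}{\mathbf y}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Spectral isolation without symmetry]{Layered planets are spectrally isolated among planets without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
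We show that the Neumann spectrum distinguishes a spherically symmetric planet with discontinuities from all nearby planets, whose wave speeds may depend on all three coordinates and whose interfaces may have other radii. This holds for almost every planet that has a thin crust, at least two interfaces, and a speed increasing with depth. In a wider class, which allows a slow outer core, every smooth isospectral deformation vanishes to infinite order. Perturbations that are odd under the antipodal map do not move any isolated multiplet to first order. We detect them by a second order coupling formula, which acquires a definite sign because of the discontinuities.
\end{abstract}

\maketitle

\section{Introduction}

We prove a local uniqueness theorem for the inverse spectral problem of a layered planet, with no symmetry imposed on the competing wave speed. De Hoop, Ilmavirta and Katsnelson showed that radial wave speeds admit no isospectral deformations, first in the smooth case \cite{HIK1} and then with discontinuities \cite{HIK2}; lower order coefficients are treated in \cite{HIK3}. These theorems concern families in which every member is radial. The uniqueness theorems for spectra labelled by angular order \cite{Hald,GGHN} also compare radial models only. Real planets are laterally heterogeneous. To justify a radial reference model by its eigenfrequencies, one has to know that lateral heterogeneity cannot go unheard.

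Linearization does not answer this question. To first order an isolated multiplet is sensitive only to heterogeneity of even spherical harmonic degree \cite{DT}, and seismologists reach the odd degrees through coupled multiplets \cite{RR}. Similarly, the result of \cite{dHI} on the periodic broken ray transform recovers only the even part of a function. An odd perturbation does shift eigenvalues at second order. However, that shift is a sum of terms of both signs with small denominators, and a smaller even perturbation might cancel it. We show that discontinuities prevent this cancellation.

Let $M=\bar B(0,1)\subset\R^3$. Radii $1=r_0>r_1>\dots>r_K>0$ divide $M$ into layers. The outermost layer is the \emph{crust} and the innermost one is the \emph{core}. A \emph{planet} is a choice of such radii and of a positive function $c$ on $M$ that is $C^\infty$ up to the boundary of each layer. We write $\spec(c)$ for the Neumann spectrum of $-c^2\Delta$, with multiplicities and without labels. For two planets with $K$ interfaces, let $\Psi$ be the radial, piecewise linear map taking each $r_k$ to $\tilde r_k$, and put
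\[
\dist_N(\tilde c,c)=\sum_k|\tilde r_k-r_k|+\max_{\text{layers}}\|\tilde c\circ\Psi-c\|_{C^N}.
\]

\subsection{Conditions on the reference planet}

From now on $c=c(r)$ is a radial planet with a nonzero jump at every interface. The following conditions concern $c$ only.
\begin{enumerate}
\item[(A1)] Smooth Herglotz condition: $\frac{d}{dr}\frac{r}{c(r)}>0$ on each closed layer.
\item[(A2)] We have $K\ge2$, the speed increases downwards across the first interface, and the maximum of $r/c$ on the core is less than its infimum outside the core.
\item[(A3)] Each ray that turns in the closed crust has epicentral distance less than $\pi$.
\item[(A4)] Non-resonance: the Diophantine conditions of section~\ref{s:nonres} hold.
\item[(A5)] The speed increases downwards across every interface, and the crust is thin: $\int_{r_1}^1dr/c<\frac12\int_0^1dr/c$.
\end{enumerate}

\subsection{Main results}

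\begin{theorem}[Local uniqueness without symmetry]\label{t:main}
Suppose $c$ satisfies \textup{(A1)--(A5)}. Then there are $N$ and $\eps_0>0$ such that every planet $\tilde c$, radial or not, with $\dist_N(\tilde c,c)<\eps_0$ and $\spec(\tilde c)=\spec(c)$ has the same interfaces as $c$ and equals $c$.
\end{theorem}

\begin{corollary}[Spectral rigidity without symmetry]
Suppose $c$ satisfies \textup{(A1)--(A5)}. If $c_\tau$, $\tau\in(-1,1)$, is an isospectral family of planets that is continuous for every $\dist_N$ and has $c_0=c$, then $c_\tau=c$ for all $\tau$.
\end{corollary}

Indeed, the set where $c_\tau=c$ is open and closed. Without (A5) we obtain rigidity in the sense of \cite{HZ1}.

\begin{theorem}[Rigidity with low velocity layers]\label{t:flat}
Suppose $c$ satisfies \textup{(A1)--(A4)}. Let $c_\tau$ be an isospectral family of planets with $c_0=c$, such that $r_k(\tau)$ and $c_\tau\circ\Psi_\tau$ depend smoothly on $\tau$. Then all their $\tau$-derivatives vanish at $\tau=0$. In particular, a family that is analytic in $\tau$ is constant.
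\end{theorem}

\begin{theorem}[Genericity]\label{t:generic}
Every radial planet satisfying \textup{(A1)--(A3)} is the member $t=0$ of an explicit smooth family of radial planets, $t\in\R^{K+3}$, in which \textup{(A4)} holds for almost every small $t$.
\end{theorem}

To our knowledge these are the first results of this type for a layered medium in which the perturbation has no symmetry. For plane domains, rigidity under symmetric deformations is proved in \cite{HZ1,DKW}, and uniqueness of nearly circular ellipses in \cite{HZ2}. The use of second order invariants for odd perturbations is familiar for potentials on the round sphere \cite{Gu}. Our treatment of radial modes in the crust follows the idea of Hochstadt and Lieberman \cite{HL}, which Hald applied to the Earth \cite{Hald}.

\subsection{Scope of the conditions}

All conditions except (A4) are open. If $K\ge2$ and $c$ is nonincreasing in $r$, then (A1)--(A3) and the first half of (A5) hold automatically. A drop in speed, as at the Earth's core--mantle boundary, is allowed in Theorem~\ref{t:flat} but not in Theorem~\ref{t:main}. We do not verify (A4) for any particular published model. Our results are local, the interfaces remain concentric spheres, and we treat the acoustic operator $c^2\Delta$ rather than the Laplace--Beltrami or the elastic operator.

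\section{Unraveling the conditions}

The letters $C$ and $\delta$ denote large and small positive constants, which may change from line to line.

\subsection{Modes and rays}\label{s:modes}

Put $x=\log r$, $w(x)=r^2/c(r)^2$, $x_k=\log r_k$ and $x_{K+1}=-\infty$. On the layer $I_k=(x_{k+1},x_k)$ the function $\sqrt w$ increases from a value $b_k$ to a value $a_k$, and $b_K=0$. Condition (A2) says that $a_1<b_0$ and that $a_K<b_i$ for $i<K$.

The eigenfunctions are $r^{-1/2}y(x)Y_{lm}$, where the $Y_{lm}$ are real orthonormal spherical harmonics and $y\in H^1(-\infty,0)$ solves
\begin{equation}\label{e:ode}
y''+qy=0,\qquad y'(0)=\tfrac12y(0),\qquad q=\lambda w-\nu^2,\quad \nu=l+\tfrac12,\quad\lambda=\omega^2 .
\end{equation}
We call $y$ a \emph{mode}. Within a layer, every solution satisfies
\begin{equation}\label{e:virial}
\bigl(\chi(y'^2+qy^2)-\chi'yy'+\tfrac12\chi''y^2\bigr)'=\bigl(2q\chi'+q'\chi+\tfrac12\chi'''\bigr)y^2 .
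\end{equation}

Let $y_n$, $n\ge1$, be the modes with $l=0$, frequency $\omega_n>0$ and $y_n(0)=1$. The function $U=r^{1/2}y_n$ solves $U_{rr}+\omega^2c^{-2}U=0$ with $U(0)=0$. Its Pr\"ufer amplitude varies by a bounded factor. Its Pr\"ufer angle at $r=1$ is $\omega t_*+O(1)$, where $t_*=\int_0^1dr/c$, and has bounded derivative in $\omega$. Hence the $\omega_n$ are uniformly separated, and
\begin{equation}\label{e:radial}
\omega_n=\frac{\pi n}{t_*}+O(1),\qquad y_n^2\le Cn^2r,\qquad \int_{I_0}y_n^2\asymp\int wy_n^2\asymp1 .
\end{equation}

For $1\le k\le K$ let $P_k$ be the set of $p\in(b_k,a_k)$ with $p<b_i$ for $i<k$ and $p>a_i$ for $i>k$. Thus $P_K=(0,a_K)$, and under (A5) $P_k=(b_k,a_k)$. A ray with parameter $p\in P_k$ crosses $I_0,\dots,I_{k-1}$ and turns at the point $x_p\in I_k$ where $w=p^2$. Put $\sigma^2=w-p^2$ and let $d\theta=p\,dx/\sigma$ be the element of epicentral distance. For $i\le k$ define
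\[
S_i=\int_{I_i}\sigma\,dx,\qquad\Theta_i=\int_{I_i}d\theta,\qquad \A_i(g)=\int_{I_i}\frac{g}{2\sigma}\,dx .
\]
In $I_k$ these integrals run over $x>x_p$.

\subsection{Potentials and their mismatch}\label{s:pot}

A \emph{profile} is a function $g(x)$. For piecewise smooth profiles we put $\|g\|=\max_i\|g\|_{C^8(I_i)}+\sup|g|/w$. For $j\in\Z$ let
\[
\cL_jv=2\sigma^2v''+w'v'+2p^2j^2v=2p^2(\partial_\theta^2+j^2)v .
\]
Let $p\in P_k$ and suppose $\sin j\Theta_i\neq0$ for $i\le k$. On the part of the ray in each layer there is a unique solution of $\cL_jv=g$ with $\partial_\theta v=0$ at both ends. We call $v$ the \emph{potential} of $g$. Its value at either end is
\begin{equation}\label{e:value}
v=\frac1{2p^2j\sin j\Theta_i}\int_{I_i}g\cos j\theta\,d\theta ,
\end{equation}
where $\theta$ is the distance from the other end. In $I_k$ the potential is even in the distance from the turning point, so it is a smooth function of $x$ up to $x_p$ when $g$ is. The \emph{mismatch} of $g$ is the vector $d^j(g)\in\R^k$ with entries
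\[
d_i^j(g)=v(x_i+)-v(x_i-).
\]
A constant profile has a constant potential and no mismatch.

We also need a quadratic form on the crust. For given $p$ and $j$, including $j=0$, let $g^\circ$ be zero below the crust and equal to $g$ minus a constant on $I_0$. The constant is chosen so that $\int_{I_0}g^\circ\cos j\theta\,d\theta=0$, with $\theta$ measured from the surface. Then $\cL_jv=g^\circ$ has a unique solution on $I_0$ with $v(x_1)=v'(x_1)=v'(0)=0$, and we set
\begin{equation}\label{e:Qj}
\cQ_j(g)=\frac12\int_{I_0}\Bigl[\sigma v''^2+\Bigl(\bigl(2\sigma+\tfrac{p^2}\sigma\bigr)j^2+\tfrac{\sigma'^2}{\sigma}-\sigma''\Bigr)v'^2\Bigr]dx .
\end{equation}
A perturbation of degree $s$ couples the angular orders $l$ and $l+j$ only when $|j|\le s$ and $j\equiv s\pmod 2$. Whenever $j$ and $s$ appear together, they are restricted in this way. The limiting coupling weights are
\[
\gamma_{js}=\frac{4^{-s}}{4\pi}\binom{s+j}{(s+j)/2}\binom{s-j}{(s-j)/2}\ge\frac1{C(s+1)},\qquad\sum_j\gamma_{js}=\frac1{4\pi}.
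\]

\subsection{The non-resonance condition}\label{s:nonres}

Let $p\in P_k$ and $\kappa_i=\sigma(x_i-)/\sigma(x_i+)$. Since $w$ jumps, $|\kappa_i-1|\ge1/C$. Given angles $\vartheta_1,\dots,\vartheta_k$, put
\[
E_0=1,\qquad E_i=E_{i-1}(\kappa_i\cos^2\vartheta_i+\kappa_i^{-1}\sin^2\vartheta_i).
\]
Let $\Gamma$ be the diagonal and $J_j$ the symmetric tridiagonal $k\times k$ matrix with
\begin{gather*}
\Gamma_{ii}=\frac{(\kappa_i^{-1}-\kappa_i)\sin\vartheta_i\cos\vartheta_i}{E_i},\\
(J_j)_{ii}=\frac{\cot j\Theta_{i-1}}{E_{i-1}}+\frac{\cot j\Theta_i}{E_i},\qquad (J_j)_{i,i+1}=\frac{-1}{E_i\sin j\Theta_i}.
\end{gather*}
Note that $J_{-j}=-J_j$. A \emph{pattern} is a vector $\vartheta\in\{0,\pi/2\}^k$. Fix $p_*\in(a_1,b_0)$. Condition (A4) is that the following hold for some $C_0$.
\begin{enumerate}
\item[(D1)] For all but finitely many modes with $\nu\le p_*\omega$ and $\int_{I_0}y^2\ge\omega^{-1}\int wy^2$, every eigenvalue of another angular order is at distance at least $\omega^{-C_0}$ from $\lambda$.
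\item[(D2)] For every $k$ and every large integer $Q$ there is a set $P_k(Q)\subset P_k$ with $|P_k\setminus P_k(Q)|\le C_0/Q$. Its points are at distance at least $1/Q$ from all $a_i$ and $b_i$, and satisfy
\[
\dist\Bigl(\sum_{i=0}^k\frac{n_iS_i}p,2\pi\Z\Bigr)\ge(Q|n|)^{-C_0},\quad|\sin j\Theta_i|\ge Q^{-C_0},\quad|\det J_j|\ge Q^{-C_0}
\]
for all $n\in\Z^{k+1}\setminus0$, all $i\le k$, all $1\le j\le Q$ and all patterns.
\end{enumerate}

\section{Proofs: Local uniqueness and rigidity}

\subsection{Auxiliary results}\label{s:aux}

Assume (A1)--(A4). Let $\tilde c\neq c$ run through a sequence of planets with $\spec(\tilde c)=\spec(c)$ and $\dist_N(\tilde c,c)\to0$ for every $N$. We suppress the index of the sequence.

Extend each smooth piece of $\tilde c^{-2}$ slightly beyond its layer, using a fixed continuous linear extension operator in the coordinates given by $\Psi$. Restrict it to the corresponding layer of $c$ and subtract $c^{-2}$. This defines a function $f$ that tends to zero in $C^\infty$ on each layer. Let $\bar f$ be its spherical mean, and put
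\begin{gather*}
\xi_i=\log(\tilde r_i/r_i),\qquad \eps=\|f\|_{L^2}+|\xi|>0,\qquad e=\|\bar f\|_{L^2}+|\xi|,\\
r^2f=\bar g(x)+\sum_{s\ge1}\sum_\mu g_{s\mu}(x)Y_{s\mu}.
\end{gather*}
By interpolation, on each layer $\|f\|_{C^N}\le\|f\|_{L^2}^{1-o(1)}$, and likewise for $\bar f$. In particular $\|g_{s\mu}\|\le\eps^{1-o(1)}$ and $\|\bar g\|\le e^{1-o(1)}$. We can also choose $s_*=\eps^{-o(1)}$ so that the part of $f$ of degree greater than $s_*$ has $L^2$ norm at most $\eps^2$. From now on $1\le s\le s_*$.

We write $F\ll G$ if $|F|\le\eps^\delta G$ eventually, for some $\delta>0$ independent of $s,\mu,j,p$. Powers of $s_*$ do not affect this relation. A statement holds for \emph{most} $p$ if it holds outside a set of measure $\ll1$.

The radial part of the perturbation acts on a mode through
\[
\Lambda(y)=\int\bar gy^2\,dx+\sum_{i=1}^K\xi_i(a_i^2-b_{i-1}^2)y(x_i)^2 .
\]
It acts on a ray with $p\in P_k$ through the first variations
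\[
\dot S_k=\A_k(\bar g+\xi_kw'),\qquad\dot S_i=\A_i(\bar g+\xi_iw')+(\xi_i-\xi_{i+1})\sigma(x_{i+1}+)\quad(i<k).
\]
Finally let $\cQ(p)=\sum_{s,\mu,j}\gamma_{js}\cQ_j(g_{s\mu})$. All the information that we take from the spectrum is in the next proposition, which is proved in section~\ref{s:coupling}.

\begin{proposition}\label{p:input}
Statements \textup{(i)--(iii)} hold for every $k$ and most $p\in P_k$.
\begin{enumerate}
\item[(i)] $\A_i(g_{s\mu})\ll\eps$ for even $s$ and $0\le i\le k$. If $\eps^2\ll e$, then also $\dot S_i\ll e$.
\item[(ii)] If $e\le\eps^{2-o(1)}$, then $d^j(g_{s\mu})\ll\eps$ for $j\ne0$.
\item[(iii)] If in addition $\|f\|_{L^2(r<r_1)}\ll\eps$, then $\|g_{s\mu}-g_{s\mu}^\circ\|\ll\eps$ for all $j$, and
\[
\dot S_0-\cQ(p)\ll\eps^2,\qquad\dot S_i\ll\eps^2\quad(1\le i\le k).
\]
\item[(iv)] We have $|\Lambda(y_n)|\le Cn^C(\eps^2+|\xi|\|f\|_\infty)$ for all $n$. If $e\le\eps^{3/2}$ and $f/\eps\rightharpoonup0$ in $L^2$, then $\Lambda(y)=o(\eps^2)$ for every fixed mode with $\lambda>0$.
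\end{enumerate}
\end{proposition}

The first two lemmas invert ray transforms. For $p\in(b_k,a_k)$ let $\cT_jg(p)=\int_{I_k}g\cos j\theta\,d\theta$, with $\theta$ measured from the turning point. Thus $\cT_0=2p\A_k$.

\begin{lemma}\label{l:abel}
Let $j\in\{0,1\}$. If $g\in L^2_{\rm loc}(\bar I_k)$ and $\cT_jg=0$ almost everywhere, then $g=0$. If $\|g\|_{C^1(I_k)}\le1$ and $|\cT_jg|\le\eta\le1$ outside a set of measure $\eta$, then $|g|\le Cw^{-C}\eta^{1/4}$ on $I_k$.
\end{lemma}

\begin{lemma}\label{l:two}
Let $j=1$ and $\|g\|_{L^2(x_K,0)}\le1$.
\begin{enumerate}
\item[(a)] Suppose $|d_1^1(g)|\le\eta\le1$ on $P_K$ outside a set of sufficiently small measure. Then there is a constant $\alpha$, with $|\alpha|\le C$, such that the potential of $g-\alpha$ satisfies $|v(x_1+)|\le C\eta^\delta$ for $0<p<a_1$.
\item[(b)] If the potential of $g$ has $v(x_1+)=0$ for almost all $p\in P_K$, then $g=0$ on $I_0$. If $1\le i<K$ and $v(x_i-)=0$ for almost all $p\in P_K$, then $g=0$ on $I_i$.
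\end{enumerate}
\end{lemma}

Part (b) comes with no estimate, so the crust needs a separate argument. This is the purpose of the next three lemmas. Let $y(x,\omega)$ be the solution of \eqref{e:ode} on $I_0$ with $l=0$ and $y(0)=1$.

\begin{lemma}\label{l:sample}
Assume \textup{(A5)}. Let $\Phi(\omega)=\int_{I_0}h\,y(x,\omega)^2dx-m$, where $m$ is a constant. Suppose $|\Phi(\omega_n)|\le\eta n^N$ for all $n$.
\begin{enumerate}
\item[(a)] If $\|h\|_{C^1}\le1$ and $\eta\le1$, then $\|h\|_{L^2}+|m|\le C\eta^\delta$.
\item[(b)] If $\psi$ is smooth on $\bar I_0$ and vanishes to order $N+3$ at $0$, then $|\int_{I_0}h\psi|\le C\eta\|\psi\|_{C^{N+3}}$.
\end{enumerate}
The constants depend on $N$.
\end{lemma}

\begin{lemma}\label{l:jets}
On the set of modes with $\lambda>0$ and $y(0)=1$, the functions $a_0^2-l(l+1)/\lambda$ and $(y^2)^{(n)}(0)$, $n=0,2,3,4,\dots$, are linearly independent.
\end{lemma}

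\begin{lemma}\label{l:mono}
Assume the hypotheses of Proposition~\ref{p:input}\textup{(iii)} and that $f/\eps\rightharpoonup0$. Choose $p_1$ and $p_2$ along the sequence so that they avoid the exceptional sets and converge to sufficiently small limits with $0<\lim p_1<\lim p_2$. Then $\cQ(p_1)\ge\eps^2/C$ and
\[
(a_0^2-p_2^2)^{3/2}\cQ(p_2)\ge(a_0^2-p_1^2)^{3/2}\cQ(p_1)-o(\eps^2).
\]
\end{lemma}

\subsection{Proof of Theorem~\ref{t:flat}}

We first show that the sequence has no limiting direction.

\begin{proposition}\label{p:weak}
If $\eps^2\ll e$, then $(\bar f,\xi)/e\rightharpoonup0$. If $e\le\eps^{2-o(1)}$, then $f/\eps\rightharpoonup0$ in $L^2$.
\end{proposition}

\begin{proof}
Pass to a weak limit. The ray integrals converge pointwise in $p$ in the layers that the ray crosses. In the core they converge in $L^2_{\rm loc}$, because Abel operators are compact. So the limit satisfies Proposition~\ref{p:input}(i) or (ii) with zero right-hand side for almost every $p\in P_K$.

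In the first case the limit $(\bar g,\xi)$ has all $\dot S_i=0$. For $i<K$, continue this identity analytically to $p^2\to-\infty$. We get $\xi_i=\xi_{i+1}$, so $\xi=0$ because $\xi_0=0$. Expanding $\A_i(\bar g)$ in $p^2$ shows that $\bar g$ is orthogonal on $I_i$ to all $w^{-n-1/2}$, and hence vanishes there. In the core we use Lemma~\ref{l:abel}.

In the second case the limit has no radial part, and its profiles of even degree vanish by the same argument. A profile $g$ of odd degree has $d^1(g)=0$. By Lemma~\ref{l:two}, $g-\alpha=0$ on $I_0$ for some constant $\alpha$. The potential of $g-\alpha$ is continuous across the interfaces. So Lemma~\ref{l:two}(b) gives $g=\alpha$ on $I_1,\dots,I_{K-1}$ in turn, and Lemma~\ref{l:abel} gives $g=\alpha$ on $I_K$. Since $r^{-2}\notin L^2(M)$, we have $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:flat}]
The pair $(f,\xi)$ is smooth in $\tau$. Suppose that it vanishes to finite order $m$, so that $\eps\asymp|\tau|^m$. If $(\bar f,\xi)$ vanishes to order less than $2m$, its leading Taylor coefficient contradicts the first part of Proposition~\ref{p:weak}. Otherwise $e=O(\eps^2)$, and the leading coefficient of $f$ contradicts the second part.
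\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}

If the theorem fails, there is a sequence as in section~\ref{s:aux}. We show that $f$ must concentrate in the crust and oscillate there. Low frequencies then force the radial part to act as if it were concentrated at the surface. High frequencies show that such a radial part cannot compensate for the oscillation.

\begin{proof}[Proof of Theorem~\ref{t:main}]
\emph{Step 1: the radial part below the crust.} Suppose that $e_*\ge\eps^2$, that $e\le\eps^{-o(1)}e_*$, and that $\dot S_i\ll e_*$ for $1\le i\le k\le K$ and most $p\in P_k$. Taking $i=k$, Lemma~\ref{l:abel} gives $\bar g+\xi_kw'\ll e_*$ on $I_k\cap\{w\ge\eps^\delta\}$. On the rest of the core this function is at most $\eps^{-o(1)}e_*w$. Hence $r^{-2}(\bar g+\xi_kw')$ has $L^2$ norm $\ll e_*$ on the $k$th layer of $M$. Taking $k=K$ and $1\le i<K$ now gives $\xi_i-\xi_{i+1}\ll e_*$.

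Put $h=\bar g+\xi_1w'$ on $I_0$. For a mode with $y(0)=1$, integrating $d(y'^2+qy^2)=\lambda y^2dw$ gives $\int y^2dw=a_0^2-l(l+1)/\lambda$, where $dw$ includes the jumps. Therefore
\begin{equation}\label{e:reduce}
\Lambda(y)=\int_{I_0}hy^2-\xi_1\Bigl(a_0^2-\frac{l(l+1)}\lambda\Bigr)+O\bigl(\eps^\delta e_*\sup(y^2/r)\bigr).
\end{equation}

\emph{Step 2: $e\le\eps^{2-o(1)}$.} Otherwise $\eps^2\ll e$ along a subsequence. By Proposition~\ref{p:input}(i), Step~1 applies with $e_*=e$. Take $m=\xi_1a_0^2$ in Lemma~\ref{l:sample}. Then \eqref{e:reduce}, \eqref{e:radial} and Proposition~\ref{p:input}(iv) give $\Phi(\omega_n)\ll n^Ce$. After dividing by $\|h\|_{C^1}+e\le\eps^{-o(1)}e$, Lemma~\ref{l:sample}(a) yields $\|h\|_{L^2}+|\xi_1|\ll e$. Together with Step~1 this says $e\ll e$, which is impossible.

\emph{Step 3: $\|f\|_{L^2(r<r_1)}\ll\eps$.} As in Step~1, it suffices to show that $g=g_{s\mu}/\eps$ satisfies $g\ll1$ on $I_k\cap\{w\ge\eps^\delta\}$ for $k\ge1$. For even $s$ this follows from Proposition~\ref{p:input}(i) and Lemma~\ref{l:abel}.

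For odd $s$ we have $d^1(g)\ll1$ for most $p$. Take $\alpha$ from Lemma~\ref{l:two}(a) and let $v$ be the potential of $g-\alpha$. Suppose $v(x_k+)\ll1$ for most $p\in P_k$, which is true for $k=1$. Then $v(x_k-)\ll1$, and so $\cT_1(g-\alpha)\ll1$ by \eqref{e:value}. Lemma~\ref{l:abel} gives $g-\alpha\ll1$ on $I_k\cap\{w\ge\eps^\delta\}$. If $k<K$, then \eqref{e:value} and (D2), with $Q$ a sufficiently small power of $1/\eps$, give $v(x_{k+1}+)\ll1$ for most $p\in P_{k+1}$. So the conclusion holds for all $k$. Where $w=\eps^\delta$ we have $|g|\le\eps^{-o(1)}w\ll1$. Hence $\alpha\ll1$, and the claim follows.

\emph{Step 4: low frequencies.} By Proposition~\ref{p:input}(iii), Step~1 applies with $e_*=\eps^2$. By Proposition~\ref{p:weak}, $f/\eps\rightharpoonup0$. So Proposition~\ref{p:input}(iv) and \eqref{e:reduce} give
\begin{equation}\label{e:fixed}
\int_{I_0}hy^2-\xi_1\Bigl(a_0^2-\frac{l(l+1)}\lambda\Bigr)=o(\eps^2)
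\end{equation}
for each fixed mode with $\lambda>0$. They also give $|\Phi(\omega_n)|\le Cn^{N-1}\eps^2$ for some $N$ and all $n$. Thus $\sup_nn^{-N}|\Phi(\omega_n)|=o(\eps^2)$. By Lemma~\ref{l:sample}(b), $\int h\psi=o(\eps^2)$ whenever $\psi$ vanishes to order $N+3$ at $0$.

Now take finite linear combinations of \eqref{e:fixed}. By Lemma~\ref{l:jets} we may prescribe the coefficient of $\xi_1$ and any finite jet at $0$ of the function paired with $h$. The only restriction comes from $(y^2)'(0)=y(0)^2$. It follows that $\xi_1=o(\eps^2)$ and that, with $m_0=\int_{I_0}h$,
\begin{equation}\label{e:dipole}
\int_{I_0}h\psi=m_0\bigl(\psi(0)-\psi'(0)\bigr)+o(\eps^2),
\end{equation}
uniformly for $\psi$ in bounded subsets of $C^\infty(\bar I_0)$.

\emph{Step 5: high frequencies.} We have $\dot S_0=\A_0(h)-\xi_1\sigma(0)$. Proposition~\ref{p:input}(iii) and \eqref{e:dipole} with $\psi=1/(2\sigma)$ give
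\[
(a_0^2-p^2)^{3/2}\cQ(p)=\tfrac14m_0\bigl(2a_0^2-2p^2+w'(0)\bigr)+o(\eps^2)
\]
for most $p\in P_K$. The first assertion of Lemma~\ref{l:mono} forces $m_0\ge\eps^2/C$. The right-hand side then drops by at least $\eps^2/C$ from $p_1$ to $p_2$. This contradicts the second assertion.
\end{proof}

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma~\ref{l:abel}]
We use the usual reduction to a Volterra equation; cf.\ \cite{dHI}. Let $u=\frac12\log w$, $x=X(u)$, $\bar u=\log a_k$ and $u_0=\log p$. The derivatives of $X$ are bounded and $X'\ge1/C$, also in the core. Since $d\theta=X'(u)(\exp(2u-2u_0)-1)^{-1/2}du$, we have
\[
\cT_jg=\int_{u_0}^{\bar u}\frac{g(u)K_0(u,u_0)}{\sqrt{u-u_0}}\,du ,
\]
where $K_0$ is bounded in $C^1$ and $K_0(u,u)=X'(u)/\sqrt2$. Let $G(u)=\int_u^{\bar u}g$. Fubini's theorem and an integration by parts give
\[
F(u_1):=\int_{u_1}^{\bar u}\frac{\cT_jg\,du_0}{\sqrt{u_0-u_1}}=K_1(u_1,u_1)G(u_1)+\int_{u_1}^{\bar u}G(u)\,\partial_uK_1(u,u_1)\,du ,
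\]
where $K_1(u,u_1)=\int_0^1K_0(u,u_1+t(u-u_1))(t-t^2)^{-1/2}dt$. By Gronwall's inequality, $|G(u_1)|\le Cw(u_1)^{-C}\sup_{u\ge u_1}|F(u)|$. This proves injectivity. Under the second hypothesis $|\cT_jg|\le C$ everywhere, so $|F|\le Cw^{-C}\eta^{1/2}$. Interpolating between this bound for $G$ and $|G''|\le C$ bounds $g$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:two}]
(a) Regard $V_0=v(x_1+)$ and $V_1=v(x_1-)$ as functions of $z=p^2$. Formula \eqref{e:value} does not depend on the signs chosen for $p$ and $\sigma$. So $V_i$ is meromorphic off $[b_i^2,a_i^2]$, and it is $O(1/z)$ at infinity. The imaginary part of $(z/(w-z))^{1/2}$ has a fixed sign on $I_i$ unless $z\in[0,b_i^2)$. Hence the poles lie in that interval. They are finite in number, since $\Theta_i$ is increasing and bounded there. By (A3), the only possible pole of $V_0$ is a simple one at $0$. Call its residue $\alpha/2$.

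Let $\mathcal C$ be a contour close to and around $[b_0^2,a_0^2]$. As $a_1<b_0$, the function $V_1$ is holomorphic inside $\mathcal C$. Fix a compact interval in $(0,a_K^2)$ free of poles, and a connected neighborhood of this interval and $\mathcal C$ on which $|V_0-V_1|\le C$. We have $|V_0-V_1|\le\eta$ on half of the interval, so the two constants theorem gives $|V_0-V_1|\le C\eta^\delta$ on $\mathcal C$. For $z$ outside $\mathcal C$,
\[
V_0(z)-\frac\alpha{2z}=\frac1{2\pi\ii}\oint_{\mathcal C}\frac{(V_0-V_1)(z')}{z-z'}\,dz' .
\]
The left side is the value at $x_1+$ of the potential of $g-\alpha$.

(b) By analytic continuation, $F(z)=\int_{I_i}g\cos\theta\,(w-z)^{-1/2}dx$ vanishes for $\Im z>0$. For almost every $p\in(b_i,a_i)$ we may let $z\to p^2+\ii0$, by dominated convergence. Below the turning point $(w-z)^{-1/2}$ tends to $\ii/|\sigma|$. Put $\phi(x)=|\int_{x_p}^xp\,dx/|\sigma||$. In the first case $\theta$ is measured from the top of the layer, and in the second from the bottom. We obtain, respectively,
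\begin{align*}
0=\Im F&=\cos\Theta_0(p)\int_{x_1}^{x_p}\frac{g\cosh\phi}{|\sigma|}\,dx,\\
0=\Re F&=\cosh\phi(x_{i+1})\int_{x_p}^{x_i}\frac{g\cos\phi}{\sigma}\,dx .
\end{align*}
The factor $\cos\Theta_0(p)$ is nonzero by (A3). Both integrals are Abel transforms, which are injective by the preceding proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:sample}]
Let $t=\int_x^0\sqrt w\,dx\in[0,t_1]$ and $y=(w(0)/w)^{1/4}\phi$. Then $\phi$ solves a Schr\"odinger equation in $t$ with smooth potential. Hence $\phi=\cos\omega t+\int_0^tK(t,t')\cos\omega t'\,dt'$, where $K$ is smooth for $|t'|\le t$ and even in $t'$ \cite{Ma}. Squaring gives
\[
2\phi^2=1+(I+\mathcal N)\cos(2\omega\,\cdot),
\]
where $\mathcal N$ is a Volterra operator whose kernel is smooth for $0\le t'\le t$. With $h_1=a_0h/w$ and $H=(I+\mathcal N^*)h_1$,
\begin{equation}\label{e:Phi}
2\Phi(\omega)=m_1+\int_0^{t_1}H(t)\cos2\omega t\,dt,\qquad m_1=\int_0^{t_1}h_1\,dt-2m .
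\end{equation}
Thus $\Phi$ is even and entire, of exponential type at most $2t_1<t_*$.

We use the theorem of Duffin and Schaeffer \cite{DS}, \cite[\S10.5]{Boas}. Let $(z_n)_{n\in\Z}$ be real and uniformly separated, with $z_n-\pi n/t_*$ bounded, and let $t'<t_*$. Then $\sup_\R|F|\le C\sup_n|F(z_n)|$ for all entire $F$ of exponential type at most $t'$. Apply this to the points $\pm\omega_n$ and to $\Phi(z)\bigl(\sin\delta(z-\omega)/(z-\omega)\bigr)^N$, with $\delta$ small. We get
\[
|\Phi(\omega)|\le C\eta(1+|\omega|)^N,\qquad\omega\in\R .
\]

(a) The integral in \eqref{e:Phi} is $O(1/\omega)$. Taking $\omega$ to be a small power of $1/\eta$ gives $|m_1|\le C\eta^\delta$. Splitting Plancherel's formula at another such power gives $\|H\|_{L^2}\le C\eta^\delta$. Since $I+\mathcal N^*$ is invertible, the claim follows.

(b) Let $\chi=(I+\mathcal N)^{-1}(\psi\sqrt w/a_0)$. It vanishes to order $N+3$ at $0$, so it has an even extension in $C_c^{N+2}(\R)$. Write $\chi(t)=\int\hat\chi(\omega)\cos2\omega t\,d\omega$. Then $\int\hat\chi=0$ and $|\hat\chi|\le C\|\psi\|_{C^{N+3}}(1+|\omega|)^{-N-2}$. By \eqref{e:Phi}, $\int h\psi\,dx=2\int\hat\chi\Phi\,d\omega$.
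\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:jets}]
The function $Y=y^2$ satisfies $Y'''=-4qY'-2q'Y$, with $Y(0)=Y'(0)=1$ and $Y''(0)=\frac12-2q_0$, where $q_0=q(0)$. By induction $Y^{(n)}(0)$ is a polynomial in $(q_0,\lambda)$ of degree $\lfloor n/2\rfloor$. For $k\ge1$, its leading part is $\frac12(-4q_0)^k$ if $n=2k$, and $\alpha_kq_0^k+\beta_kw'(0)\lambda q_0^{k-1}$ if $n=2k+1$. Here $\beta_1=-2$ and $\beta_k=-4\beta_{k-1}-(4k-3)(-4)^{k-1}$ for $k\ge2$, so $(-1)^k\beta_k>0$. Since $w'(0)>0$, the polynomials with $n\ne1$ are independent. The function $a_0^2-l(l+1)/\lambda=(q_0+\frac14)/\lambda$ is not a polynomial. Finally, a polynomial in $(\nu^2,\lambda)$ that vanishes at all modes is zero, because each $l$ has infinitely many eigenvalues.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:mono}]
Let $p$ be $p_1$ or $p_2$, let $g$ be the restriction of $g_{s\mu}$ to $I_0$, and let $v$ be as in \eqref{e:Qj}. Extend $g$ and $v$ evenly across $x=0$, and then by zero. Extend $\theta$, measured from the surface, as an odd function. We omit errors that are $\ll\eps$, such as $g-g^\circ$. Constants may depend on $\lim p$.

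\emph{Absence of low frequencies.} Choose $p_0\in P_K$ outside the exceptional sets, with a positive limit and with $\Theta_0(p_0)\le1$. Let $\theta_0$ be its angle variable, and assume $p<p_0/4$. Expand $g$ in the orthogonal basis $\exp(\ii m\theta_0)$, $m\equiv s\pmod2$, of $L^2(-\frac\pi2,\frac\pi2)$. By Proposition~\ref{p:input}(iii), the coefficients with $|m|\le s$ are $\ll\eps$.

Let $t$ and $\tilde t$ be two of the variables $x,\theta,\theta_0$, continued smoothly a little beyond $\pm x_1$. Let $\chi$ be a continuous, piecewise smooth cutoff. Two integrations by parts give
\begin{equation}\label{e:nonstat}
\int\chi\exp\ii(mt-\zeta\tilde t)\,d\tilde t=O(m^{-2})\qquad\text{if }|m|\ge2|\zeta|\max|d\tilde t/dt| .
\end{equation}
Since $|d\theta/d\theta_0|\le p/p_0$, the Fourier transform of $g$ in $\theta$ satisfies
\[
|\hat g(\zeta)|+|\hat g'(\zeta)|\le Cs^{-3/2}\|g\|_{L^2}\qquad\text{for }|\zeta|\le sp_0/(2p).
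\]
Now $2p^2(j^2-\zeta^2)\hat v=\widehat{g^\circ}$, and the right side vanishes at $\pm j$. Hence $(|j|+|\zeta|)\hat v$ has $L^2$ norm at most $Cs^{-3/2}\|g\|_{L^2}$ on this range. Outside the range $|\zeta|\ge2s$, so $\zeta^2|\hat v|\le C|\widehat{g^\circ}|$. It follows that
\[
s\|v'\|_{L^2}+\|j^2v\|_{L^2}+\|v''\|_{L^2}\le C\|g\|_{L^2}.
\]
Apply \eqref{e:nonstat} again, with $|dx/d\theta|\le a_0/p$, and put $\kappa=\lim p_0/(9a_0)$. The Fourier transform of $j^2v$ in $x$ then has $L^2$ norm at most $Cs^{-1/2}\|g\|_{L^2}$ on $|\zeta|\le2\kappa s$. Note that $\kappa$ does not depend on $p$.

\emph{The leading term of $\cQ$.} Fix a smooth even function $0\le\chi_1\le1$ that is $0$ on $[-1,1]$ and $1$ outside $[-2,2]$. Let $T$ be the Fourier multiplier $j^2\zeta^{-2}\chi_1(\zeta/\kappa s)$ in the variable $x$, so $0\le T\le\kappa^{-2}$. We regard $g$ and $v$ as families indexed by $(s,\mu,j)$, with inner product $\frac12\sum\gamma_{js}\int_\R$.

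For each fixed $s$, weak convergence and compactness give $\|v\|_{H^1}=o(\eps)$, and $\|T(\phi g)\|_{L^2}=o(\eps)$ for bounded $\phi$. For large $s$ we have the estimates above, and $\|[T,\phi]\|=O(1/s)$ for bounded Lipschitz $\phi$. So in the norm of families
\[
v'=o(\eps),\qquad j^2v=-Tv''+o(\eps),\qquad g=2(\sigma^2-p^2T)v''+o(\eps).
\]
Here $\sigma$ is extended evenly, and by a constant beyond $\pm x_1$. Moreover, in any product applied to $g$, we may commute $T$ with Lipschitz factors at a cost of $o(\eps)$. In particular $\langle\phi T^ng,g\rangle\ge-o(\eps^2)$ for $\phi\ge0$, as one sees by approximating $\phi$ uniformly by squares of Lipschitz functions.

Take $p$ so small that $p^2\kappa^{-2}\le\frac12\min\sigma^2$, and solve for $v''$ by a Neumann series. In \eqref{e:Qj} use $j^2\int\phi v'^2=-\int j^2v(\phi v''+\phi'v')$. The result is
\[
\cQ(p)=\sum_{n\ge0}\langle\phi_nT^ng,g\rangle+o(\eps^2),\qquad\sum_{n\ge0}\phi_nt^n=\frac{1+(2+p^2/\sigma^2)t}{8\sigma^3(1-p^2t/\sigma^2)^2},
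\]
with uniform geometric convergence. All $\phi_n$ are nonnegative, and $\phi_0=1/(8\sigma^3)$. The hypotheses give $\langle g,g\rangle\asymp\eps^2$, which proves the lower bound. Both $p^2/\sigma^2$ and $(a_0^2-p^2)/\sigma^2$ are nondecreasing in $p$, because $w\le a_0^2$ on the crust. Hence so is each $(a_0^2-p^2)^{3/2}\phi_n$. This proves the second assertion.
\end{proof}

\section{The coupling formula and its proof}\label{s:coupling}

It remains to prove Proposition~\ref{p:input}. We write down the second order consequences of isospectrality, and then evaluate them on modes with prescribed phases at the interfaces.

\subsection{Perturbation of a multiplet}

Fix a mode $y$. Let $L_j=-\partial_x^2+(\nu+j)^2-\lambda w$, with the boundary condition of \eqref{e:ode}. Let $G_j=\sum(\tilde\lambda-\lambda)^{-1}\tilde y\otimes\tilde y$ be its reduced inverse. The sum runs over the modes of order $l+j$ with $\tilde\lambda\ne\lambda$, normalized by $\int w\tilde y^2=1$. Put
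\[
Z_j(g)=\lambda\langle gy,G_j(gy)\rangle,\qquad
\gamma(l,j,s)=\frac{2l+2j+1}{8\pi}\int_{-1}^1\mathsf P_l\mathsf P_{l+j}\mathsf P_s ,
\]
where the $\mathsf P_l$ are Legendre polynomials. For $s\le l$ and $2m=2l+j+s$, Adams' formula \cite{Ad} reads
\begin{equation}\label{e:adams}
\gamma(l,j,s)=\gamma_{js}\frac{2l+2j+1}{2m+1}\prod_{i=m-s+1}^m\frac{2i}{2i-1}=\gamma_{js}\Bigl(1+\frac j{2\nu}+O(s^C\nu^{-2})\Bigr).
\end{equation}

\begin{lemma}\label{l:schur}
Consider modes with $\omega\ge2$ and $\int wy^2\le\omega$ whose eigenvalues are at distance at least $\omega^{-C_0}$ from those of all other modes. In the setting of section~\ref{s:aux}, $\Lambda(y)$ and the numbers $\int g_{s\mu}y^2$, for even $s\le l$, are
\begin{equation}\label{e:first}
O\bigl(\omega^C(\eps^2+|\xi|\|f\|_\infty)\bigr).
\end{equation}
If $e\le\eps^{3/2}$ and $l\ge s_*$, then
\begin{equation}\label{e:second}
\Lambda(y)+\sum_{s,\mu,j}\gamma(l,j,s)Z_j(g_{s\mu})=O(\omega^C\eps^{7/3}).
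\end{equation}
Moreover, Proposition~\ref{p:input}\textup{(iv)} holds.
\end{lemma}

\begin{proof}
The function $V=\tilde c^{-2}-c^{-2}$ equals $f$ plus a function supported between $r_i$ and $\tilde r_i$. The latter equals the jump of $c^{-2}$, with the appropriate sign, up to $O(\|f\|_\infty+|\xi|)$. By the Sobolev and trace inequalities, multiplication by $V$ has norm $O(\eps)$ from $H^1(M)$ to its dual.

Let $\lambda>0$ be any eigenvalue of $c$. Let $\Pi$ be its eigenprojection and $\G\colon(H^1)^*\to H^1$ the reduced inverse of $-\Delta-\lambda c^{-2}$. An eigenfunction $\tilde u$ of $\tilde c$ with the same eigenvalue satisfies $\tilde u=\Pi\tilde u+\lambda\G V\tilde u$. It also satisfies $\langle V\tilde u,u'\rangle=0$ for $u'$ in the range of $\Pi$. If $\lambda\|\G V\|\le\frac12$, the map $\tilde u\mapsto\Pi\tilde u$ is injective. It is then onto, because the multiplicities agree. So for all $u,u'$ in the range of $\Pi$,
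\begin{equation}\label{e:schur}
\langle Vu,u'\rangle+\lambda\langle\G Vu,Vu'\rangle=O(\lambda^2\|\G\|^2\eps^3)\|u\|_{H^1}\|u'\|_{H^1}.
\end{equation}
If $\lambda\|\G V\|>\frac12$, this bound is trivial. In both cases the first term is $O(\lambda\|\G\|\eps^2)\|u\|_{H^1}\|u'\|_{H^1}$.

For the modes in question $\|\G\|\le\omega^C$. Replace the thin shells in $V$ by the radial surface measures that appear in $\Lambda$. This changes the first term of \eqref{e:schur} by $O(\omega^C|\xi|(\|f\|_\infty+|\xi|))$. By the addition theorem, the resulting matrix on the multiplet has trace $(2l+1)\Lambda(y)$. Its squared Hilbert--Schmidt norm is at least
\[
(2l+1)\Bigl(\Lambda(y)^2+\sum_{s\text{ even}}\sum_\mu\gamma(l,0,s)\Bigl(\int g_{s\mu}y^2\Bigr)^2\Bigr).
\]
This gives \eqref{e:first}. If $e\le\eps^{3/2}$, we may drop the thin shells, $\bar f$ and the degrees above $s_*$ from the second term of \eqref{e:schur}. Taking the trace and using the addition theorem again gives \eqref{e:second}.

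By \eqref{e:radial} and (D1), the estimate \eqref{e:first} applies to all but finitely many $y_n$. The remaining ones are covered by \eqref{e:schur} directly. If $f/\eps\rightharpoonup0$ and $e\le\eps^{3/2}$, then $Vu=o(\eps)$ in $(H^1)^*$ for fixed $u$, by compactness. So \eqref{e:schur} gives $\Lambda(y)=o(\eps^2)$.
\end{proof}

\subsection{Modes with prescribed phases}

Fix $p\in P_k(Q)$. For a real solution of $y''+qy=0$, put
\[
\by=\sigma^{1/2}y-\ii\sigma^{-1/2}y'/\omega\qquad(x>x_p).
\]
Going down through $x_i$ multiplies $\Re\by$ by $\kappa_i^{1/2}$ and $\Im\by$ by $\kappa_i^{-1/2}$.

\begin{lemma}\label{l:wkb}
Let $D\ge Q$, let $R$ exceed a sufficiently large power of $D$, and let $\beta=\nu-p\omega$. Suppose $|\omega-R|\le D$ and $|\beta|\le D$. Then the following hold with errors $O(D^C/R)$.
\begin{enumerate}
\item[(a)] If $i<k$ and $|\by(x_i-)|=1$, then $|\by|=1$ on $I_i$, and $\arg\by$ increases by $\omega S_i-\beta\Theta_i$ across $I_i$.
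\item[(b)] If $y$ decays at $-\infty$ and $|\by(x_k-)|=1$, then $\arg\by(x_k-)=\omega S_k-\beta\Theta_k+\phi$ modulo $\pi$, where $\phi$ depends only on $p$ and $R$. Also $\int_{x<x_p-\omega^{-1/2}}y^2=O(\omega^{-10})$.
\item[(c)] For these solutions and $\|g\|_{C^8}\le1$, we have $\int_{I_i}gy^2=\A_i(g)$ for $i\le k$, and $\lambda^{-1}\int_{I_i}gy'^2=\A_i(\sigma^2g)$ for $i<k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i<k$ the equation reads
\[
\by'=\ii\Bigl(\omega\sigma-\frac{p\beta}\sigma\Bigr)\by+\Bigl(\frac{\sigma'}{2\sigma}-\frac{\ii p\beta}\sigma\Bigr)\bar\by+O(D^C/R)|\by| .
\]
A substitution $\by\mapsto\by+O(D^C/R)\bar\by$ removes the term with $\bar\by$. This gives (a). Part (c) for $i<k$ follows by integrating the terms with $\by^2$ by parts.

Below $x_p-\frac12\omega^{-1/2}$ we have $-q\ge Q^{-C}\omega^{3/2}$. By comparison with an exponential, the region $x<x_p-\omega^{-1/2}$ carries a fraction $O(\omega^{-11})$ of $\int_{-\infty}^{x_k}y^2$. The function $\chi=\sigma^{-1}\int_{x_p}^xg/(2\sigma)$ is smooth up to $x_p$ and solves $2\sigma^2\chi'+w'\chi=g$. Extend it, with $C^3$ norm at most $Q^C$, so that it vanishes near the bottom of $I_k$. Below $x_p$ this equation then holds up to $O(Q^C|x-x_p|^2)$. Integrating \eqref{e:virial} gives
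\[
\int_{I_k}gy^2=\A_k(g)+O(D^C/R)\Bigl(1+\int_{-\infty}^{x_k}y^2\Bigr).
\]
Taking $g=1$ bounds the last integral by $Q^C$. This proves (c) and the decay estimate.

Finally, let $\partial$ be $\partial_\omega$ or $\partial_\beta$. The Wronskian identity gives
\begin{equation}\label{e:angle}
\partial\arg\by(x_k-)=\frac1\omega\int_{-\infty}^{x_k}(\partial q)y^2+O(1/\omega).
\end{equation}
By (c), these two derivatives are $S_k$ and $-\Theta_k$, up to the stated error. Integration gives (b).
\end{proof}

Fix a large number $B$ and put $\eta=Q^{-B}$. In what follows, exponents $C$ do not depend on $B$.

\begin{lemma}\label{l:modes}
There is $B'=B'(B)$ with the following property. For large $Q$, any $p\in P_k(Q)$ and any angles $\vartheta_1,\dots,\vartheta_k$, there is a mode with
\[
\omega\asymp Q^{B'},\qquad|\nu-p\omega|\le\eta,\qquad\arg\by(x_i+)=\vartheta_i+O(\eta)\pmod\pi .
\]
The other frequencies of the same angular order are at distance at least $Q^{-C}$. The errors in Lemma~\ref{l:wkb} are at most $\eta$, also when $\nu$ is changed by at most $Q$.
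\end{lemma}

\begin{proof}
By (D2) and the Erd\H os--Tur\'an--Koksma inequality, any $Q^{CB}$ consecutive values of $l$ give points $\nu(S_0,\dots,S_k)/p$ that are $\eta^2$-dense in the torus $(\R/2\pi\Z)^{k+1}$. Take $D=Q^{CB+2}$ and $R=Q^{B'}$, with $B'$ so large that the errors in Lemma~\ref{l:wkb} are below $\eta^2$.

Set $\omega=\nu/p$. Consider the solution that satisfies the surface condition, for which $\by(0)$ is real up to $O(1/\omega)$. The phases $\omega S_0,\dots,\omega S_{k-1}$ control its angles at $x_1,\dots,x_k$ one after another. The phase $\omega S_k$ controls the difference between the angles at $x_k-$ of the decaying solution and of this solution. So we can choose $l$ such that the angles are the prescribed ones and the difference lies in $\pi\Z$, both up to $Q^C\eta^2$.

Now vary $\omega$ with $\nu$ fixed, so that $\partial q=2\omega w>0$. By \eqref{e:angle} and its analogue on $(x_k,0)$, the difference increases at a rate between $Q^{-C}$ and $Q^C$. A change of $\omega$ by $O(Q^C\eta^2)$ therefore produces a mode, and the next mode is at least $Q^{-C}$ away.
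\end{proof}

We normalize these modes by $|\by(0)|=1$. Then $|\by(x_i-)|^2=E_i+O(Q^C\eta)$ and $\int wy^2\le Q^C$. By (D1), Lemma~\ref{l:schur} applies to them. The quantity $(a_i^2-b_{i-1}^2)y(x_i)^2$ equals the increase of $\sigma|\by|^2$ on going down through $x_i$. Hence
\begin{equation}\label{e:linear}
\begin{aligned}
\int gy^2&=\sum_{i=0}^kE_i\A_i(g)+O(Q^C\eta\|g\|),\\
\Lambda(y)&=\sum_{i=0}^kE_i\dot S_i+O\bigl(Q^C\eta(\|\bar g\|+|\xi|)\bigr).
\end{aligned}
\end{equation}

\subsection{The coupling formula}

\begin{proposition}\label{p:coupling}
Let $B$ be large. Let $y$ be a mode from Lemma~\ref{l:modes} whose angles $\vartheta_i$ are within $\eta^{1/2}$ of a pattern. Let $|j|\le Q$. Then the bilinear form of $Z_j$ is bounded by $Q^C\omega$ in the norm $\|\cdot\|$, and the following hold for $\|g\|\le1$.
\begin{enumerate}
\item[(a)] If $j\ne0$, and $g$ has potential $v$ and mismatch $d$, then
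\[
Z_j(g)=\nu j\int gvy^2-p^2j^2\omega\,\bigl\langle(J_j+\Gamma)^{-1}d,d\bigr\rangle+O(Q^C\eta\omega).
\]
\item[(b)] $|Z_0(g)|\le Q^C\bigl(1+\omega\sum_i|\A_i(g)|\bigr)$.
\item[(c)] If $g=g^\circ$ and $v$ is as in \eqref{e:Qj}, then
\[
Z_j(g)=\nu j\int gvy^2-\tfrac12j^2\A_0(gv)-\cQ_j(g)+O(Q^C\eta).
\]
\end{enumerate}
In \textup{(a)}, $v$ is extended slightly below $x_p$ with $C^4$ norm at most $Q^C$, in the same way for $j$ and $-j$. The extension vanishes where $w\le p^2/2$ and near the bottom of $I_k$.
\end{proposition}

\begin{proof}
\emph{The transmission problem.} For $j\ne0$ we seek $H$ with $L_jH=0$ away from $x_1,\dots,x_k$. We require that $H$ decays at $-\infty$, satisfies the surface condition, and has the jumps
\[
(H,H')(x_i-)-(H,H')(x_i+)=d_i\,(y,y')(x_i).
\]
Form $\mathbf H$ from $H$ as we formed $\by$ from $y$. Put $\zeta=\mathbf H/\by$ and
\[
X_i=\Im(\bar\by\mathbf H)(x_i)=-\omega^{-1}(yH'-y'H)(x_i),\qquad X_0=X_{k+1}=0 .
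\]
The number $X_i$ is the same on both sides of $x_i$.

Neglect relative errors $O(Q^C\eta)$ for the moment. By Lemma~\ref{l:wkb}, the values of $\zeta$ at the top and bottom of $I_i$ satisfy $\zeta_{\rm top}=\exp(-\ii j\Theta_i)\zeta_{\rm bot}$. For $i=k$ this holds with a real number $\zeta_{\rm bot}$. Their imaginary parts are $X_i/E_i$ and $X_{i+1}/E_i$. Therefore
\[
\Re\zeta_{\rm top}=\frac{X_{i+1}-X_i\cos j\Theta_i}{E_i\sin j\Theta_i},\qquad\Re\zeta_{\rm bot}=\frac{X_{i+1}\cos j\Theta_i-X_i}{E_i\sin j\Theta_i}.
\]
So $\Re\zeta(x_i+)-\Re\zeta(x_i-)=(J_jX)_i$. On the other hand, the jump condition and the rule for crossing $x_i$ give $\Re\zeta(x_i-)=\Re\zeta(x_i+)+d_i+\Gamma_{ii}X_i$. The problem thus reduces to $(J_j+\Gamma)X=-d$.

By (D2), and since $\Gamma=O(Q^C\eta^{1/2})$, this matrix has an inverse of norm at most $Q^C$. The same elimination solves the problem for arbitrary jumps of $(H,H'/\omega)$, with a bound $Q^C$. The exact problem is an $O(Q^C\eta)$ perturbation of this finite linear system. So it has a unique solution, of size at most $Q^C$, and
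\begin{equation}\label{e:X}
X=-(J_j+\Gamma)^{-1}d+O(Q^C\eta).
\end{equation}
The system stays invertible when the frequency in $L_j$ is changed by at most $Q^{-C}$. So no eigenvalue of order $l+j$ lies within $Q^{-C}\omega$ of $\lambda$. For $j=0$ the same holds apart from $\lambda$ itself, by Lemma~\ref{l:modes}.

\emph{The resolvent.} For $F=F_0+\sum_{i=0}^kF^i\delta_{x_i}$ let $\|F\|_*=\|F_0\|_{L^2(dx/w)}+\sum|F^i|$. The spectral gap gives $\|G_jF_0\|_{L^2(w\,dx)}\le Q^C\omega^{-1}\|F_0\|_*$. In a layer with $i<k$, variation of constants and Lemma~\ref{l:wkb} give
\[
\sup_{I_i}|\phi|\le Q^C\bigl(\|\phi\|_{L^2(I_i)}+\omega^{-1}\|L_j\phi\|_{L^2(I_i)}\bigr).
\]
So the values $G_jF_0(x_i)$ obey the same bound. By symmetry $\|G_j\delta_{x_i}\|_{L^2(w\,dx)}\le Q^C/\omega$, and the last inequality then bounds the values of $G_j\delta_{x_i}$. Hence
\begin{equation}\label{e:res}
|\langle F,G_j\tilde F\rangle|\le Q^C\omega^{-1}\|F\|_*\|\tilde F\|_* .
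\end{equation}
This proves the bound on the bilinear form.

\emph{The correction to the mode.} Put $Y=\nu jvy+v'y'$ and $\psi=j^2v-v''$. In each layer, direct differentiation gives
\begin{equation}\label{e:ansatz}
L_jY=\lambda(\cL_jv)y+\bigl(\nu j+2(\nu^2-p^2\lambda)\bigr)\psi y+\psi'y' .
\end{equation}
At the ends of a layer $v'=0$, so there $Y=\nu jvy$ and $Y'=(\nu jv+v'')y'$. Therefore $U=Y+\nu jH$ is continuous, and
\[
L_jU=\lambda gy+F,\qquad\|F\|_*\le Q^C\omega .
\]
Here we used that $\cL_jv-g$ vanishes above $x_p$ and is $O(Q^C|x-x_p|^2)$ just below it, together with the decay of $y$ and $|g|\le w$. The coefficient of $\delta_0$ in $F$ is only $O(Q^C)$, because $y'(0)=\frac12y(0)$. Expanding $\langle L_jU-F,G_j(L_jU-F)\rangle$ and using \eqref{e:res}, we get
\begin{equation}\label{e:var}
Z_j(g)=\int gyU-\lambda^{-1}\langle F,U\rangle+O(Q^C/\omega).
\end{equation}

If $j=0$ and all $\A_i(g)=0$, we can still solve $\cL_0v=g$ with the same end conditions, and we take $U=Y=v'y'$. The component of $U$ along $y$ is $O(Q^C)$, since $\int wv'yy'=-\frac12\int(wv')'y^2$. Also $\lambda\int gy^2=-\langle F,y\rangle=O(Q^C\omega)$. So \eqref{e:var} holds in this case too.

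\emph{Evaluation.} We have $\lambda^{-1}\langle F,U\rangle=O(Q^C)$ and
\[
\int gyY=\nu j\int gvy^2-\frac12\int(gv')'y^2 .
\]
This proves (b) when all $\A_i(g)$ vanish. In general, subtract from $g$ a multiple of $w$ in each layer and use the bound on the bilinear form.

For $j\ne0$, \eqref{e:ansatz} and Green's formula in each layer give
\[
\lambda\int gyH=\sum_{\text{layers}}\bigl[YH'-Y'H\bigr]+O(Q^C\omega)=\nu j\omega\langle d,X\rangle+O(Q^C\omega).
\]
Together with \eqref{e:X} and \eqref{e:var}, this proves (a).

In case (c) we have $H=0$ and $U(x_1)=0$, so the point masses in $F$ are negligible. The terms with $yy'$ in $\lambda^{-1}\langle F,U\rangle$ are negligible after an integration by parts. By Lemma~\ref{l:wkb}(c),
\[
Z_j(g)=\nu j\int gvy^2-\A_0\bigl(\tfrac12(gv')'+p^2j^2\psi v+\sigma^2\psi'v'\bigr)+O(Q^C\eta).
\]
Substitute $g=2\sigma(\sigma v')'+2p^2j^2v$ and integrate by parts, using $v'=0$ at both ends. The term $\A_0(\cdots)$ becomes $\frac12j^2\A_0(gv)+\cQ_j(g)$.
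\end{proof}

\subsection{Proof of Proposition~\ref{p:input}}

Part (iv) is contained in Lemma~\ref{l:schur}. For the rest, fix $B$ so large that $Q^C\eta^{1/2}\le Q^{-1}$ for all the exponents $C$ that occur. Let $Q=\lceil\eps^{-\alpha}\rceil$, where $\alpha>0$ is chosen afterwards. Eventually $Q$ exceeds $s_*$ and every factor $\eps^{-o(1)}$, and $P_k(Q)$ contains most $p$. By taking $\alpha$ small, we make $\omega^C$ an arbitrarily small power of $1/\eps$.

(i) Combine \eqref{e:first} and \eqref{e:linear}. For even $s$ and every pattern, $\sum_iE_i\A_i(g_{s\mu})\ll\eps$, with a gain of at least $Q^C\eta$. Changing $\vartheta_m$ from $0$ to $\pi/2$ multiplies $E_m,\dots,E_k$ by $\kappa_m^{-2}$ and leaves the other $E_i$ unchanged. Taking differences bounds every tail of the sum, and hence every term, with a loss $Q^C$. The same argument applies to $\dot S_i$ when $\eps^2\ll e$.

(ii) Take $\vartheta_i=\pm\eta^{1/2}$, with the signs chosen so that $\Gamma$ is positive. Then $Q^{-C}\eta^{1/2}\le\Gamma\le Q^C\eta^{1/2}$. The potential and the mismatch are even in $j$, while $J_j$ is odd, and
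\[
(J_j+\Gamma)^{-1}+(-J_j+\Gamma)^{-1}=-2J_j^{-1}\Gamma J_j^{-1}+O(Q^C\eta).
\]
So Proposition~\ref{p:coupling}(a) gives
\begin{equation}\label{e:positive}
Z_j(g)+Z_{-j}(g)=2p^2j^2\omega\,\bigl\langle\Gamma J_j^{-1}d,J_j^{-1}d\bigr\rangle+O(Q^C\eta\omega\|g\|^2).
\end{equation}
The main term is nonnegative for all $j$ and all degrees at once. It is at least $Q^{-C}\eta^{1/2}\omega|d|^2$.

Insert \eqref{e:positive} and \eqref{e:adams} into \eqref{e:second}. The terms with $j=0$ are $O(Q^C\eta\omega\eps^2)$, by Proposition~\ref{p:coupling}(b) and the proof of (i). So is $\Lambda(y)$, because $e\le\eps^{2-o(1)}$. Hence
\[
\sum_{s,\mu}\sum_{j>0}|d^j(g_{s\mu})|^2\le Q^C\eta^{1/2}\eps^2+\omega^C\eps^{7/3}\ll\eps^2 .
\]

(iii) Below the crust the profiles are $\ll\eps$ in the norm $\|\cdot\|$, by interpolation. Let $j\ne0$. By \eqref{e:value} and (D2), with $Q$ a sufficiently small power of $1/\eps$, we have $v(x_1-)\ll\eps$ for most $p$. By (ii), also $v(x_1+)\ll\eps$. The constant subtracted in the definition of $g_{s\mu}^\circ$ is $2p^2j^2v(x_1+)$. For $j=0$ that constant is $\A_0(g_{s\mu})/\A_0(1)$, which is $\ll\eps$ by (i). Thus $\|g_{s\mu}-g_{s\mu}^\circ\|\le\eps^{1+\delta}$ for most $p$.

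Now choose a new $\alpha$, small compared with this $\delta$, and restrict $p$ also to the new set $P_k(Q)$. Replacing $g_{s\mu}$ by $g^\circ_{s\mu}$ in \eqref{e:second} then costs an error $\ll\eps^2$. Apply Proposition~\ref{p:coupling}(c) and sum over $j$. The terms $\gamma_{js}\nu j\int gvy^2$ cancel in pairs. The correction $j/(2\nu)$ in \eqref{e:adams} leaves $\frac12\gamma_{js}j^2\int gvy^2$, which cancels $-\frac12\gamma_{js}j^2\A_0(gv)$ up to the permitted error. With \eqref{e:linear} we obtain
\[
\sum_{i=0}^kE_i\dot S_i-\cQ(p)\ll\eps^2
\]
for every pattern, again with a gain of at least $Q^C\eta$. Since $\cQ(p)$ and $E_0=1$ do not depend on the pattern, taking differences as in (i) completes the proof.\qed

\appendix

\section{Planets satisfying (A4)}

We prove Theorem~\ref{t:generic}. The parameter is $t=(t',t'')\in\R^3\times\R^K$.

In the crust, fix a nonzero $\chi\ge0$ in $C_c^\infty(I_0)$. Let $\psi_1=\chi'$ and $\psi_2=2w\chi'+w'\chi$. Let $\psi_3\in C_c^\infty(I_0)$ be nonnegative and equal to $1$ on the support of $\chi$. Replace $w$ by $w+\sum t_i'\psi_i$.

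In the layer $I_k$, $k\ge1$, write $x=X(u)$ with $u=\frac12\log w$. Replace $X'$ by $(1+t_k''\chi_k)X'$. Here $\chi_k=1$ for $k<K$. The function $\chi_K\ge0$ is smooth, equals $1$ near the top of the core, and vanishes near its center. Then stack the layers again, starting from the surface.

Near the center the planet is only rescaled, so it remains smooth. The numbers $a_i$, $b_i$ and $\kappa_i$ do not change.

\subsection{Condition (D1)}

Fix $t''$. Let $y$ be a mode as in (D1), with $\omega$ large. Let $\tilde y$ be a mode of another order with $|\lambda-\tilde\lambda|\le\omega^{-6}$. Normalize both in $L^2(w\,dx)$ and put $m_i=\int\psi_iy^2$ and $z=\nu^2/\lambda$, and likewise for $\tilde y$. We claim that for small $t'$,
\begin{equation}\label{e:trans}
\max_i|m_i-\tilde m_i|\ge\omega^{-5}.
\end{equation}

Suppose not. On compact subsets of $z<b_0^2$, solutions in the crust have Liouville--Green expansions to all orders. The oscillating part of $y^2$ contributes $O(\omega^{-\infty})$ to $m_i$, because $\psi_i$ has compact support. Since $\int\chi'/\sigma=\int\chi w'/(2\sigma^3)>0$, we have $m_1\asymp m_3\asymp\int_{I_0}y^2\ge\omega^{-1}$. By \eqref{e:virial}, both modes satisfy $m_2-2zm_1=O(|t'|+\omega^{-2})m_3$. Hence $\tilde z$ is close to $z$, and the expansions apply to $\tilde y$ too.

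For both modes they give $m_2/m_1=F(t',z,1/\omega)+O(\omega^{-4})$, with $F$ smooth and $F(0,z,0)=2z$. Thus $\partial_zF\ge1$, and $z-\tilde z=O(\omega^{-4})$. This contradicts $|\nu^2-\tilde\nu^2|\ge2$ and proves \eqref{e:trans}.

We have $\partial\lambda/\partial t_i'=-\lambda m_i$. So by \eqref{e:trans} some partial derivative of $\lambda-\tilde\lambda$ is at least $\omega^{-4}$ in absolute value. Along a coordinate line, the eigenvalues $\lambda_n$ of a fixed order are simple and satisfy
\[
\ddot\lambda_n=2\lambda_n\psi_{nn}^2-2\lambda_n^2\sum_{m\ne n}\frac{\psi_{nm}^2}{\lambda_m-\lambda_n},
\]
where $\psi_{nm}$ are the matrix elements of $\psi_i$ in the normalized modes. In $\sum_{n\le N}\ddot\lambda_n$, the small denominators with $m\le N$ cancel in pairs, and the terms with $m>N$ are nonpositive. So this sum has a polynomial upper bound. Since the first derivatives are polynomially bounded, $\dot\lambda_n$ has total variation at most $\omega^C$.

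Cut the line into at most $\omega^C$ intervals, on each of which the derivative of $\lambda-\tilde\lambda$ varies by less than $\frac12\omega^{-4}$. It follows that the set of $t'$ for which a given pair violates (D1) has measure at most $\omega^{C-C_0}$. The number of pairs in a dyadic range of frequencies grows polynomially. For large $C_0$, the Borel--Cantelli lemma gives (D1) for almost every small $t'$. The size of this neighborhood does not depend on $t''$.

\subsection{Condition (D2)}

Fix $t'$. Consider $p\in P_k$ at distance at least $1/Q$ from all $a_i$ and $b_i$. For $1\le i\le k$, the quantities $S_i$ and $\Theta_i$ depend on $t''$ only through $t_i''$. They are affine in $t_i''$, with slopes between $Q^{-C}$ and $Q^C$. The functions $S_0/p$ and $\Theta_0$ are monotone in $p$, with the same bounds on the absolute values of their derivatives. So the first inequality in (D2) fails on a set of $(t'',p)$ of measure at most $Q^C(Q|n|)^{-C_0}$. The second fails on a set of measure at most $Q^{C-C_0}$.

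Let $D_m$ be the leading principal minors of $J_j$, with $D_0=1$. Then
\[
D_m=D_{m-1}E_m^{-1}\cot j\Theta_m+(\text{terms independent of }t_m''),
\]
and $D_{m-1}$ and $E_m$ are independent of $t_m''$. Since $|\cot'|\ge1$, we have $|D_m|\ge Q^{-C_0/K}|D_{m-1}|$ outside a set of $t''_m$ of measure $Q^{C-C_0/K}$.

Sum over $n$, $j$, $i$, $m$ and the patterns. For large $C_0$, the set of bad pairs $(t'',p)$ has measure at most $Q^{-3}$. So the set of $t''$ for which the bad $p$ have measure greater than $1/Q$ has measure at most $Q^{-2}$. The Borel--Cantelli lemma gives (D2) for almost every $t''$. Fubini's theorem completes the proof of Theorem~\ref{t:generic}.\qed

\end{document}
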